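\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Classifying convex ancient solutions to the affine and super-affine curve shortening flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the convex ancient solutions, compact or not, to the flow of plane curves with speed $\kappa^\alpha$ for every $\alpha\ge\frac13$. For the affine flow, $\alpha=\frac13$, they are lines, translating parabolas and shrinking ellipses. For every $\alpha>\frac13$ there are exactly four, up to symmetries: the line, a translator, the shrinking circle and one oval. The proof combines Sturm's theorem on sign changes with a blow-down that scales the two axes differently.
\end{abstract}

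\maketitle

\section{Introduction}

Let $\alpha>0$. A family of convex plane curves $X(\cdot,t)$ moves by the $\alpha$-curve shortening flow if
\begin{equation}\label{flow}
\frac{\partial X}{\partial t}=\kappa^{\alpha}\mathbf n,
\end{equation}
where $\kappa$ denotes the curvature and $\mathbf n$ the inward unit normal. For $\alpha=1$ this is the curve shortening flow. For $\alpha=\frac13$ it is the affine curve shortening flow (ACSF), which commutes with unimodular affine maps. The forward behaviour of closed convex curves is known from the work of Gage and Hamilton \cite{GH}, Sapiro and Tannenbaum \cite{ST} and Andrews \cite{An98,An03}. They shrink to a point, which is elliptic if $\alpha=\frac13$ and round if $\alpha>\frac13$.

Our subject is ancient solutions, those defined on a time interval $(-\infty,T)$. Chen \cite{Chen} proved that the compact convex ancient solutions of ACSF are shrinking ellipses. Ivaki \cite{Iv} gave another proof, and the higher dimensional affine normal flow had been treated by Loftin and Tsui \cite{LT}. For $\alpha=1$ the convex ancient solutions were classified by Wang \cite{Wang}, Daskalopoulos, Hamilton and \v Se\v sum \cite{DHS}, and Bourni, Langford and Tinaglia \cite{BLT}. For $\alpha>\frac12$, Chen \cite{Chen2} showed that a compact one is a circle or lies in a strip. Choi and Sun \cite{CS} classified the compact ones for $\alpha\le\frac13$, and those of finite entropy for $\alpha>\frac13$. The closest work to ours is by Bourni, Clutterbuck, Nguyen, Stancu, Wei and Wheeler \cite{B}. For $\frac12<\alpha\le1$ they constructed an ancient oval and showed that noncompact solutions translate. They proved that the oval is unique when $\frac23<\alpha\le1$. To our knowledge, uniqueness was open for all other $\alpha>\frac13$, and even existence was open for $\frac13<\alpha\le\frac12$. We settle the whole range and remove the compactness hypothesis.

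By a \emph{convex solution} we mean a family of closed convex sets $K(t)\subset\R^2$ with nonempty interior whose boundaries are connected curves moving by \eqref{flow}. Locally in space and time these curves are graphs of functions $u$ with $u_t,u_x,u_{xx}$ continuous. We allow $\kappa$ to vanish, and we identify a solution with its restrictions to shorter time intervals. The \emph{symmetries} of \eqref{flow} are rigid motions, time translations and the scalings
\[
K^\lambda(t)=\lambda K(\lambda^{-1-\alpha}t),\qquad\lambda>0.
\]
The \emph{translator} is the solution with $\kappa^\alpha=\cos\theta$, where $\theta\in(-\frac\pi2,\frac\pi2)$ is the angle of the outer normal (see \cite{Ur}). It is a parabola for $\alpha=\frac13$, and for $\alpha>1$ it is completed by two half-lines.

\begin{theorem}\label{main}
Up to symmetries, the following hold.
\begin{enumerate}
\item For every $\alpha>0$, the only noncompact convex ancient solutions of \eqref{flow} are the stationary line and the translator.
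\item For every $\alpha>\frac13$, there are exactly two compact convex ancient solutions of \eqref{flow}: the shrinking circle, and an oval which is symmetric in two perpendicular lines.
\end{enumerate}
\end{theorem}

Combining (1) with \cite{Chen}, every convex ancient solution of ACSF is a line, a translating parabola or a shrinking ellipse. Together with \cite{CS}, the theorem completes the classification of convex ancient solutions for all $\alpha>0$.

The uniqueness proof in \cite{B} needs sharp asymptotics for the tips. We avoid these by showing that the support functions of two ovals cross at most once in each quadrant, whatever their relative scale. This requires only the shape of an oval at $t=-\infty$ up to diagonal linear maps. For $\alpha\ge\frac12$ that shape is a square. For $\frac13<\alpha<\frac12$ we find it, along a sequence of times, as a self-similar solution of a limit equation whose two axes shrink at different rates.

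\section{Preliminary lemmas}

A \emph{body} is a compact convex set with nonempty interior. It is \emph{regular} if its boundary is smooth with $\kappa>0$. We write $f\approx g$ if $f/g$ lies between two positive constants.

Let $e_\theta=(\cos\theta,\sin\theta)$ and $h(\theta,t)=\sup_{X\in K(t)}\langle X,e_\theta\rangle$. For directions in which the supremum is attained on a compact set, let $v(\theta,t)$ be the value of $\kappa^\alpha$ there. If that set is a segment, then $v=0$. The function $v$ is continuous and $h_t=-v$. By Sard's theorem for the Gauss map, $v(\cdot,t)>0$ almost everywhere. On $\{v>0\}$ the solution is smooth by interior regularity, and the nonnegative measure $\rho=h_{\theta\theta}+h$ has density $v^{-1/\alpha}$.

Besides the comparison principle, we use the following known results.

\smallskip
(F1) \cite{An98,An03} Every body is the initial value, in the Hausdorff sense, of a unique convex solution, which shrinks to a point after a finite \emph{lifetime}. The solution is regular at all positive times if $\alpha\le1$ or if the initial body is regular. In all cases it is regular near the final time $T$. If $\alpha>\frac13$, its dilation about the final point by $((1+\alpha)(T-t))^{-1/(1+\alpha)}$ converges to the unit disc.

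By comparison with dilates, the solution and its lifetime depend continuously on the initial body.

\smallskip
(F2) (Harnack inequality \cite{Chow,An94}) For a regular compact solution starting at time $t_0$, the function $(t-t_0)^{\alpha/(1+\alpha)}v$ is nondecreasing in $t$.

Equivalently, $h$ is a concave function of $(t-t_0)^{1/(1+\alpha)}$, and $(t-t_0)^{-1/(1+\alpha)}\rho$ is nonincreasing. These two statements pass to limits, so they hold for all compact solutions. Letting $t_0\to-\infty$, we see that a compact ancient solution shrinking to the origin at time $0$ satisfies
\begin{equation}\label{harnack}
v_t\ge0,\qquad v_{\theta\theta}+v\ge0,\qquad |t|v\le h,
\end{equation}
the first two in the sense of distributions. In particular $v(\cdot,t)$ is a support function.

\smallskip
(F3) \cite[Corollary 2.2, Theorem 3.1]{AGN} For a body of area $\pi$ put
\[
\mathcal E(K)=\sup_{z\in K}\frac{\alpha}{\alpha-1}\log\Big(\frac1{2\pi}\int_0^{2\pi}(h-\langle z,e_\theta\rangle)^{1-1/\alpha}d\theta\Big),
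\]
with the mean of the logarithm if $\alpha=1$, and extend $\mathcal E$ by scale invariance. If $\alpha>\frac13$, then $\mathcal E\ge0$, with equality only for discs, and $\mathcal E$ is nonincreasing along regular solutions.

The displayed expression is monotone under inclusion and changes by $\log\lambda$ under dilation by $\lambda$. So $\mathcal E$ is continuous, and it is nonincreasing along all compact solutions.

\smallskip
(F4) (Sturm's theorem \cite{Mat,Ang}) If $D_t=A\,D_{\theta\theta}+B\,D$ on the circle, with $A>0$ and $B$ smooth, then the number $Z(D(\cdot,t))$ of sign changes is nonincreasing in $t$.

Note that $Z$ is lower semicontinuous under uniform convergence.

\begin{lemma}\label{sturm}
Let $K,\bar K$ be compact ancient solutions shrinking to the origin at time $0$, and let $D=h-\bar h$.
\begin{enumerate}
\item $Z(D(\cdot,t))$ is nonincreasing in $t$.
\item If $D(\cdot,t_0)\ge0$, then $D\equiv0$ for $t\ge t_0$.
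\item The same conclusion holds if $\bar K$ is the mirror image of $K$ in the line $\R e_\phi$ and $D(\cdot,t_0)\ge0$ on $(\phi,\phi+\pi)$.
\end{enumerate}
\end{lemma}

\emph{Proof.} Where $v$ and $\bar v$ are positive,
\begin{equation}\label{lin}
D_t=A(D_{\theta\theta}+D)
\end{equation}
with $A$ smooth and positive. Convolve $h(\cdot,t_0)$ and $\bar h(\cdot,t_0)$ with the heat kernel of the circle. This produces regular bodies. It does not increase $Z$, and it preserves the hypotheses of (2) and (3); in (3), $D$ is odd about $\phi$ and $\phi+\pi$. Apply (F4) and the maximum principle to the flows of these bodies and pass to the limit. This proves (1), and shows that the sign conditions in (2) and (3) persist for $t\ge t_0$.

Suppose $D(\cdot,t_0)\not\equiv0$ in (2) or (3). Choose $\theta_0$ at which $D,v,\bar v$ are all positive at time $t_0$. Since $v,\bar v$ are nondecreasing in time, \eqref{lin} holds near $\{\theta_0\}\times[t_0,0)$. So $D(\theta_0,t)>0$ for all $t\in[t_0,0)$. Near $t=0$ both solutions are regular. The strong maximum principle and the Hopf lemma then give, at some time, $D\ge c>0$ in case (2) and $D\ge c\sin(\theta-\phi)$ on $(\phi,\phi+\pi)$ in case (3). By \eqref{lin} these inequalities persist, which contradicts $D\to0$ as $t\to0$. Hence $D(\cdot,t_0)\equiv0$, and uniqueness in (F1) finishes the proof. \qed

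\begin{lemma}\label{rect}
For fixed $r>0$, the lifetime of the rectangle $[-\ell,\ell]\times[-r,r]$ tends to infinity as $\ell\to\infty$. Its centre is an interior point throughout the lifetime.
\end{lemma}

\emph{Proof.} The second claim follows from symmetry. If $\alpha\le1$, the area $4\ell r$ decreases at the rate $\int\kappa^\alpha ds\le(2\pi)^\alpha(4\ell+4r)^{1-\alpha}$, which gives the first claim. If $\alpha>1$, scale so that $r=\frac\pi2$. The Angenent ovals $\{\cos y\ge e^s\cosh x,\ |y|<\frac\pi2\}$ move by curve shortening flow in $s$, and have $\kappa\le2$ for $s\le-1$. With $s=1-\ell+2^{\alpha-1}t$ they start inside the rectangle and have speed $2^{\alpha-1}\kappa\ge\kappa^\alpha$. So they are inner barriers for a time $2^{1-\alpha}(\ell-2)$. \qed

\section{Proof of the main theorem in the noncompact case}

Let $\alpha>0$ and let $K(t)$ be a convex ancient solution which is noncompact at some time. The sets $K(t)$ decrease with $t$.

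\smallskip
Step 1. \emph{The recession cone of $K(t)$ is independent of $t$.} Let $e$ be a unit recession direction of $K(t_0)$ and let $B_r(z)\subset K(t_0)$. Then $z+se$ is the centre of a rectangle in $K(t_0)$ of half-sides $s$ and $r$. By Lemma \ref{rect}, for any $t_1>t_0$ we have $z+se\in K(t_1)$ for all large $s$. So $e$ is a recession direction of $K(t_1)$.

If the cone contains a line, then $K(t)$ is a stationary half-plane. Otherwise, after a rotation, the interior of the Gauss image is a fixed interval $I=(-\beta,\beta)$ with $0<\beta\le\frac\pi2$. We assume this from now on.

\smallskip
Step 2. \emph{Let $C_R(t)$ be the solution starting from $K(t_0)\cap\overline{B}_R$ at time $t_0$. Then $\operatorname{int}K(t)\subset\bigcup_RC_R(t)\subset K(t)$ for $t\ge t_0$.} The second inclusion is the comparison principle. For the first, take $t_0=0$ and $B_r\subset K(0)$. Fix $\varepsilon>0$ and a time $t_1>0$, and put $\eta=\varepsilon r$, so that $K(0)+B_\eta\subset(1+\varepsilon)K(0)$. Choose $\ell$ so that a rectangle of half-sides $\ell$ and $\eta/2$ has lifetime greater than $t_1$.

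If $z\in K(0)$ and $|z|=\varrho$ is large, then $z/|z|$ is as close as we please to a recession direction. Hence the segment $z+[-\ell,\ell]z/|z|$ lies within distance $\eta/2$ of $K(0)$. So $z$ is the centre of such a rectangle contained in $(1+\varepsilon)C_R(0)$, once $R\ge\varrho+\ell+\eta$. It follows that for $0\le t\le t_1$ the scaled solution $C_R^{1+\varepsilon}(t)$ contains $K(0)\cap\partial B_\varrho$, and therefore $K(t)\cap\partial B_\varrho$, in its interior. The comparison principle in $B_\varrho$ gives
\[
K(t)\cap B_\varrho\subset(1+\varepsilon)\,C_R\big((1+\varepsilon)^{-1-\alpha}t\big),\qquad 0\le t\le t_1.
\]
If $z\in\operatorname{int}K(s)$, then $(1+\varepsilon)z\in K((1+\varepsilon)^{1+\alpha}s)$ for small $\varepsilon$. Thus $z\in C_R(s)$ for large $R$.

\smallskip
Step 3. By Step 2, the support functions of $C_R(t)$ increase to $h$ on $I$. So (F2) holds for $K$ on $I$. Letting $t_0\to-\infty$ shows that $\rho$ is nonincreasing in $t$, that is, $v_{\theta\theta}+v\ge0$ on $I$. Hence, at a fixed time, $f=v/\cos\theta$ is a convex function of $p=\tan\theta$, with $f\ge0$ and $f\not\equiv0$.

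Each end of the curve has infinite length and finite total curvature, and $\kappa$ is continuous. Therefore $v\to0$ along some sequence tending to each endpoint of $I$. (If the end is a half-line, approach its initial point.) If $\beta<\frac\pi2$, convexity would give $f\equiv0$. So $\beta=\frac\pi2$. Now $f=o(|p|)$ along sequences tending to $\pm\infty$, so $f$ is constant and $v=c(t)\cos\theta$ with $c(t)>0$. Then $\rho_t=-(v_{\theta\theta}+v)=0$, and $\rho=v^{-1/\alpha}$ shows that $c$ is constant. Thus $K$ is a scaled translator, which proves Theorem \ref{main}(1). \qed

\section{Existence and symmetry of ovals}

From now on $\alpha>\frac13$. An \emph{oval} is a compact convex ancient solution which shrinks to the origin at time $0$ and is not the shrinking circle. A set is \emph{symmetric} if it is invariant under reflection in both coordinate axes. For a symmetric body we write $L=h(0)$ and $W=h(\frac\pi2)$.

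The construction below follows the scheme of White \cite{Wh} and Wang \cite{Wang}.

\begin{lemma}\label{exist}
An oval exists.
\end{lemma}

\emph{Proof.} Flow the rectangle $[-j,j]\times[-1,1]$, $j\ge3$. By (F1) the ratio $L/W$ passes from $j$ to $1$. After a time translation and a scaling, the solution $K_j$ lives on $[-T_j,0)$ and has $L/W=2$ at time $-1$. Since $K_j(-1)$ has lifetime $1$, its dimensions are bounded above and below independently of $j$.

By (F2), $h$ is concave in $\tau=(t+T_j)^{1/(1+\alpha)}$, and it vanishes at $t=0$. So $h/(\tau(0)-\tau(t))$ is nondecreasing. The quotient $(\tau(0)-\tau(t))/|t|$ lies between $\tau(0)/((1+\alpha)T_j)$ and $\tau(0)/T_j$. Hence
\[
h(\cdot,t)\le(1+\alpha)|t|\,h(\cdot,-1)\qquad\text{for }-T_j\le t\le-1.
\]
As $W$ is decreasing, this gives $j\le2(1+\alpha)T_j$, so $T_j\to\infty$. By Blaschke's selection theorem and continuous dependence, a subsequence converges to an ancient solution with $L/W=2$ at time $-1$. \qed

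\smallskip
Let $w(t)$ be the least width of $K(t)$, and let $e(t)$ be a unit vector parallel to a strip of width $w(t)$ containing $K(t)$. We also regard $h$ as a function of unit vectors. The first paragraph of the next proof is Chen's argument \cite{Chen}, with $\mathcal E$ in place of the affine isoperimetric ratio; see also \cite{CS}.

\begin{lemma}\label{thin}
For an oval, as $t\to-\infty$,
\[
\frac{\operatorname{diam}K(t)}{w(t)}\to\infty,\qquad\frac{|t|}{w(t)^{1+\alpha}}\to\infty,\qquad\frac{h(\pm e(t),t)}{w(t)}\to\infty.
\]
\end{lemma}

\emph{Proof.} Suppose the first ratio is bounded along $t_i\to-\infty$. The bodies $|t_i|^{-1/(1+\alpha)}K(t_i)$ contain the origin and have lifetime $1$. So they subconverge to a body, which starts a solution $\bar K(s)$, $-1\le s<0$. For any $t<0$ and any such $s$ we have $\mathcal E(K(t))\le\lim\mathcal E(K(|t_i|s))=\mathcal E(\bar K(s))$. The right side tends to $0$ as $s\to0$ by (F1). So every $K(t)$ is a disc, a contradiction.

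By John's lemma, $K(t)$ contains a rectangle with sides comparable to $w(t)$ and to the diameter. The second limit follows from Lemma \ref{rect} and scaling.

Suppose that $h(e,t)\le Cw$, where $e=\pm e(t)$ and $w=w(t)$. Then $0\le h(\cdot,s)\le(C+1)w$ for $t\le s<0$ on the half circle centred at $e$. Let $\psi\ge0$ be a rotated copy of a fixed smooth function, with integral $1$ and support in that half circle. Then
\[
\int\psi v^{-1/\alpha}d\theta\le\int(\psi_{\theta\theta}+\psi)h\,d\theta\le C'w.
\]
By Jensen's inequality, $\int\psi v\,d\theta\ge(C'w)^{-\alpha}$. Integrating over $s\in[t,0)$ gives $|t|\le C''w^{1+\alpha}$. This is impossible for large $|t|$, which proves the third limit. \qed

\begin{lemma}\label{sym}
After a rotation, an oval is symmetric and $L/W\to\infty$ as $t\to-\infty$.
\end{lemma}

\emph{Proof.} Rotate so that $e(t_i)=e_{\theta_i}$ with $\theta_i\to0$ along some sequence $t_i\to-\infty$. Put $D^\phi(\theta,t)=h(\theta,t)-h(2\phi-\theta,t)$.

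Step 1. \emph{$Z(D^\phi(\cdot,t))\le4$ for all $\phi$ and $t$.} By Lemma \ref{sturm}(1) and lower semicontinuity, it suffices to treat a fixed $\phi\notin\frac\pi2\mathbb Z$ and $t=t_i$ with $i$ large. Let $\bar K,\bar e$ be the mirror images of $K=K(t_i)$ and $e=e(t_i)$ in $\R e_\phi$. Then $\det(e,\bar e)$ is bounded away from $0$. With $m=\min h(\pm e)$, every unit vector $\nu$ satisfies
\[
h(\nu)\ge m|\langle\nu,e\rangle|-w,\qquad\bar h(\nu)\ge m|\langle\nu,\bar e\rangle|-w.
\]
So at a zero $\nu$ of $D^\phi$, the common value $H=h(\nu)=\bar h(\nu)$ is at least $cm-w$. Thus $H/w\to\infty$, uniformly over the zeros.

Let $X=se+O(w)$ and $\bar X=\bar s\bar e+O(w)$ be points of $K$ and $\bar K$ on the common supporting line. Then $|s|/w$ and $|\bar s|/w$ tend to infinity, and $s\langle e,\nu\rangle>0$, $\bar s\langle\bar e,\nu\rangle>0$. Hence $\det(X,\bar X)$ is nonzero and has the sign of $\langle e,\nu\rangle\langle\bar e,\nu\rangle\det(e,\bar e)$. On the other hand, each one-sided $\theta$-derivative of $D^\phi$ at $\nu$ equals $-\det(X,\bar X)/H$ for a suitable choice of $X,\bar X$. The zeros of $\langle e,\nu\rangle\langle\bar e,\nu\rangle$ are not zeros of $D^\phi$, and they cut the circle into four arcs. On each arc $D^\phi$ crosses zero strictly and in only one direction. So it has at most four zeros.

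Step 2. Since $D^\phi$ is odd about $\phi$, Step 1 shows that it changes sign at most once on $(\phi,\phi+\pi)$. Fix $t=t_i$ with $i$ large. The set of $\phi$ with sign pattern $(+,-)$ on this interval and the set with pattern $(-,+)$ are open and disjoint. If $\phi$ is in neither, then $\R e_\phi$ is an axis of $K(t)$ for all $t\ge t_i$, by Lemma \ref{sturm}(3).

By Lemma \ref{thin}, both $h(\theta_i)$ and $h(\theta_i+\pi)$ exceed $w\ge h(\theta_i\pm\frac\pi2)$. Evaluating $D^\phi$ at $\phi+\frac\pi4$ and $\phi+\frac{3\pi}4$, we find that the angles $\phi=\theta_i-\frac\pi4$, $\theta_i+\frac\pi4$, $\theta_i+\frac{3\pi}4$ have patterns $(+,-)$, $(-,+)$, $(+,-)$. So there is an axis between the first two angles, and another between the last two.

The mirror image in an axis $\R e_\phi$ of a point $h(e)e+O(w)$ of $K(t_i)$ lies within $w$ of $\R e$. This forces $\sin2(\phi-\theta_i)\to0$. Thus the two axes converge to the coordinate axes, and every $K(t)$ is symmetric. By Lemma \ref{thin} and continuity, either $L/W$ or $W/L$ tends to infinity. In the second case we rotate by $\frac\pi2$. \qed

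\section{The shape of an oval as $t\to-\infty$}

All ovals are now placed as in Lemma \ref{sym}. For a symmetric body define
\[
G(q)=\max_{(x,y)\in K}(qx+y)=\sqrt{1+q^2}\,h(\theta),\qquad q=\cot\theta.
\]
This function is even, and $\max(W,qL)\le G\le W+qL$ for $q\ge0$. The boundary point with normal $(q,1)$ is
\[
(x,y)=(G_q,\ G-qG_q).
\]
For an oval put $U=-G_t$, $v_0=v(0,t)=-L'$, $v_1=v(\frac\pi2,t)=-W'$, and
\[
\sigma=\frac1\alpha-1\in(-1,2).
\]
By \eqref{harnack}, $v(\cdot,t)$ is the support function of a symmetric set. So $U$ is convex in $q$, and for $q\ge0$
\begin{equation}\label{U}
0\le qU_q\le U,\qquad\max(v_1,qv_0)\le U\le v_1+qv_0.
\end{equation}
As $v\not\equiv0$, we have $U>0$ for $q>0$. There the relation $\rho=v^{-1/\alpha}$ becomes
\begin{equation}\label{G}
G_{qq}=(1+q^2)^{(\sigma-2)/2}\,U^{-\sigma-1}.
\end{equation}
Moreover $L\ge\int_0^\infty G_{qq}\,dq$, with equality if $v_1>0$, and $W\ge\int_0^\infty qG_{qq}\,dq$, with equality if $v_0>0$.

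If $v_1\ge cv_0$, then $v_1>0$ and $U\approx v_1$ on $[0,1]$. In that case $L=\int_0^\infty G_{qq}\le C\int_0^\infty qG_{qq}\le CW$. Since $L/W\to\infty$, we conclude that
\[
\delta:=v_1/v_0\to0\qquad\text{as }t\to-\infty.
\]
Set $F_j(\delta)=\int_0^\infty q^j(1+q^2)^{(\sigma-2)/2}(\delta+q)^{-\sigma-1}dq$. For large $|t|$, \eqref{U} and \eqref{G} give
\begin{equation}\label{LW}
W\approx v_0^{-1/\alpha}F_1(\delta),\qquad\text{and}\qquad L\approx v_0^{-1/\alpha}F_0(\delta)\ \text{ if }\delta>0.
\end{equation}

\begin{lemma}\label{square}
Let $\alpha\ge\frac12$. As $t\to-\infty$, the body $\diag(L,W)^{-1}K(t)$ converges to $[-1,1]^2$, and for every $m>0$
\[
L(mt)/L(t)\to m,\qquad W(mt)/W(t)\to1.
\]
\end{lemma}

\emph{Proof.} Here $\sigma\le1$. Since $\max(\delta,q)\le U/v_0\le\delta+q$,
\begin{equation}\label{Wasy}
v_0^{1/\alpha}W\to F_1(0)\in(0,\infty)\ \text{ if }\sigma<1,\qquad v_0^2W=\log\frac1\delta+O(1)\ \text{ if }\sigma=1.
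\end{equation}
As $\delta\to0$, the product $\delta F_0(\delta)$ tends to $0$ if $\sigma<1$, and it is bounded if $\sigma=1$. In both cases $\delta L/W\to0$. By \eqref{harnack}, $|t|v_0\le L$, so $|t|v_1/W\le\delta L/W\to0$. Hence $W(mt)/W(t)\to1$.

Next let $m>1$ and $r=v_0(t)/v_0(mt)\ge1$. If $\sigma<1$, then $r\to1$ by \eqref{Wasy}. If $\sigma=1$, we use $v_1(mt)\le v_1(t)$, which gives $\delta(mt)\le r\delta(t)$. Then for large $|t|$
\[
\frac{W(mt)}{W(t)}=(1+o(1))\,r^2\,\frac{\log(1/\delta(mt))}{\log(1/\delta(t))}\ge\frac{(1+o(1))r^2}{1+\log r}\ge(1+o(1))\,r,
\]
and again $r\to1$. Since $L\to\infty$, l'H\^opital's rule gives $L(mt)/L(t)\to m$. The case $m<1$ follows.

The normalized body has $\tilde G(q)=G(\varepsilon q)/W$, where $\varepsilon=W/L\to0$. For fixed $k>1$,
\[
\int_{1/k}^kq\tilde G_{qq}\,dq\le\frac{1}{v_0^{1/\alpha}W}\int_{\varepsilon/k}^{k\varepsilon}q^{-\sigma}dq\to0
\]
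by \eqref{Wasy}. So every limit body has $\tilde G$ affine on $(0,\infty)$ and $L=W=1$. It is therefore the square. \qed

\smallskip
For the rest of this section $\frac13<\alpha<\frac12$, so $1<\sigma<2$ and ovals are regular. Now $F_0\approx\delta^{-\sigma}$ and $F_1\approx\delta^{1-\sigma}$. By \eqref{LW}, the quantity $\Theta=(L^2W^\sigma)^\alpha$ satisfies $\Theta\approx L/v_0\approx W/v_1$. Hence $-\Theta'=\alpha\Theta(2v_0/L+\sigma v_1/W)\approx1$, and $\Theta\approx|t|$. With \eqref{harnack} and \eqref{U}, this gives for large $|t|$
\begin{equation}\label{bounds}
cG\le|t|U\le G,\qquad c\le L^2W^\sigma|t|^{-1/\alpha}\le c^{-1}.
\end{equation}

A \emph{model solution} is a family of symmetric bodies $K(t)$, $t<0$, such that $G$ is smooth on $\R\times(-\infty,0)$, \eqref{bounds} holds for all $t<0$ with some $c>0$, and, with $U=-G_t$ and for $q\ge0$,
\begin{equation}\label{model}
G_{qq}=U^{-\sigma-1},\qquad U_t\ge0,\qquad 0\le qU_q\le U,\qquad\lim_{q\to\infty}y=0.
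\end{equation}
Differentiating in $t$ gives $U_t=\alpha U^{\sigma+2}U_{qq}$, so $U$ is convex in $q$.

An \emph{admissible rescaling} of $K$ is a family $\Delta^{-1}K(Tt)$, where $T>0$, and $\Delta=\diag(\Lambda_1,\Lambda_2)$ is positive with $\Lambda_1^2\Lambda_2^\sigma=T^{1/\alpha}$. It has $\tilde G(q,t)=G(\varepsilon q,Tt)/\Lambda_2$ with $\varepsilon=\Lambda_2/\Lambda_1$. Admissible rescalings preserve \eqref{bounds} and \eqref{model}, and they turn \eqref{G} into
\begin{equation}\label{Geps}
\tilde G_{qq}=(1+\varepsilon^2q^2)^{(\sigma-2)/2}\,\tilde U^{-\sigma-1}.
\end{equation}
A \emph{blow-down sequence} is a sequence of admissible rescalings with $T\to\infty$ and $\Lambda_2\approx W(-T)$. Then also $\Lambda_1\approx L(-T)$, by \eqref{bounds}.

\begin{lemma}\label{compact}
Every blow-down sequence of an oval or of a model solution has a subsequence converging to a model solution. The bodies converge in the Hausdorff distance, locally uniformly in $t$, and $G$ converges smoothly on compact sets.
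\end{lemma}

\emph{Proof.} For an oval $\varepsilon\to0$ in \eqref{Geps}. For a model solution we read \eqref{Geps} with $\varepsilon=0$. By \eqref{bounds}, $\tilde G\approx\tilde U\approx1+|q|$ on compact time intervals. The equation
\[
\tilde U_t=\alpha(1+\varepsilon^2q^2)^{(2-\sigma)/2}\,\tilde U^{\sigma+2}\tilde U_{qq}
\]
is then uniformly parabolic on compact sets. The Krylov--Safonov and Schauder estimates give smooth subconvergence, and Blaschke's theorem gives convergence of the bodies. The last condition in \eqref{model} holds in the limit because
\begin{equation}\label{ybound}
0\le\tilde y(q)=\int_q^\infty s\,\tilde G_{qq}(s)\,ds\le C(1+q)^{1-\sigma}.
\end{equation}
The other conditions pass to the limit directly. \qed

\smallskip
The next lemma is the main point for $\alpha<\frac12$. The two stretchings of the axes give two positive solutions of one linear Dirichlet problem, and we show that they become proportional as $t\to-\infty$. This is in the spirit of the uniqueness theorems for positive entire solutions in \cite{HPS}.

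\begin{lemma}\label{selfsim}
Every limit $S$ of a blow-down sequence of a model solution is self-similar:
\begin{equation}\label{ss}
S(t)=\diag(|t|^a,|t|^b)\,S(-1),
\end{equation}
where $a,b>0$, $2\alpha a+(1-\alpha)b=1$ and $a\ne b$. Two model solutions of the form \eqref{ss} with the same $a,b$ differ by a positive diagonal matrix.
\end{lemma}

\emph{Proof.} Step 1. Let $K$ be a model solution and put $\mathcal L=\partial_t-\alpha U^{\sigma+2}\partial_{qq}$. We have $\alpha U^{\sigma+2}G_{qq}=\alpha U$ and $\alpha U^{\sigma+2}G_{qqq}=-U_q$. Therefore
\begin{equation}\label{jacobi}
\mathcal LU=0,\qquad\mathcal L(qx)=-2\alpha U,\qquad\mathcal Ly=-(1-\alpha)U.
\end{equation}
For a function $f$ put $\Phi[f]=U^2(f/U)_q$. If $\mathcal Lf=c_0U$ with $c_0$ constant, then $(f/U)_t=\alpha U^\sigma\Phi[f]_q+c_0$. So $\Phi=\Phi[f]$ solves
\begin{equation}\label{Phi}
\Phi_t=\alpha U^2(U^\sigma\Phi_q)_q+2\frac{U_t}U\Phi.
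\end{equation}
We obtain three solutions of \eqref{Phi} which vanish at $q=0$ and are nonnegative for $q>0$:
\begin{gather*}
P=\Phi[qx]=x(U-qU_q)+qU^{-\sigma},\\
N=-\Phi[y]=yU_q+qU^{-\sigma},\qquad U_q=-\Phi[1].
\end{gather*}
An admissible rescaling multiplies $P$ and $N$ by the same constant. So $M(t)=\sup_{q>0}N/P$ is replaced by $M(Tt)$.

Consider the rescalings with $\Lambda_2\approx W(-T)$, on a compact time interval. There $U\approx1+q$. Also $U_q\le C\min(q,1)$, by \eqref{model} and the interior estimates. With \eqref{ybound} we get
\begin{equation}\label{NP}
N\approx q(1+q)^{-\sigma}\le CP,
\end{equation}
with constants independent of $T$. Hence $0<M(t)\le C$ for all $t<0$.

Step 2. \emph{$M$ is nonincreasing.} Let $t_0<t_1<0$ and $\eta>0$. The solution $M(t_0)P-N+\eta U_q$ of \eqref{Phi} is nonnegative at $t=t_0$ and vanishes at $q=0$. It is positive for large $q$, uniformly in $t\in[t_0,t_1]$, because $N\to0$ while $U_q\ge(U(q)-U(0))/q\ge c$. By the maximum principle on a bounded rectangle it is nonnegative. Letting $\eta\to0$ gives $M(t_1)\le M(t_0)$.

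So $k=\lim_{t\to-\infty}M(t)\in(0,\infty)$ exists, and $kP-N\ge0$ for all $t$.

Step 3. \emph{$kP=N$ on $S$.} Let $K_i\to S$ be the blow-down sequence, with time factors $T_i$, and let $\Phi_i=kP_i-N_i\ge0$ on $q\ge0$. Suppose that $\lim\Phi_i$ is positive at some point at a time $s_0$. Fix $s_0<s_1<s_2<0$. The strong maximum principle and the Hopf lemma for the limit, together with smooth convergence, give $c_1>0$ such that for large $i$
\[
\Phi_i\ge c_1q\qquad\text{on }[0,1]\times[s_1,s_2].
\]
On $[1,\infty)\times[s_1,s_2]$ we use the barrier $\Psi=c_1e^{-A}(E-1)$, where
\[
E=\exp\Big(A\Big(q^{1-\sigma}-\frac{s_2-t}{s_2-s_1}\Big)\Big).
\]
Write $U=U_i$. Then $U^\sigma E_q=-(\sigma-1)A(U/q)^\sigma E$. The function $U/q$ is nonincreasing in $q$ and bounded below. Since $\sigma<2$ and $q\ge1$,
\[
\alpha U^2(U^\sigma E_q)_q\ge\alpha(\sigma-1)^2A^2(U/q)^{\sigma+2}q^{2-\sigma}E\ge cA^2E.
\]
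On the other hand $E_t=AE/(s_2-s_1)$. So for large $A$, independent of $i$, $\Psi$ is a subsolution of $\Psi_t=\alpha U^2(U^\sigma\Psi_q)_q$. By \eqref{Phi} and $U_t\ge0$, $\Phi_i$ is a supersolution of the same equation.

We have $\Psi\le0$ at $t=s_1$ and $\Psi\le c_1$ at $q=1$, while $\limsup\Psi\le0$ uniformly as $q\to\infty$. Hence $\Phi_i\ge\Psi$. In particular $\Phi_i(q,s_2)\ge c_1e^{-A}Aq^{1-\sigma}$ for $q\ge1$.

By \eqref{NP} we now have $\Phi_i\ge c_2N_i$ at time $s_2$ for all $q>0$, with $c_2>0$ independent of $i$. Thus $M(T_is_2)\le k/(1+c_2)$, which contradicts the definition of $k$.

Step 4. On $S$ we have $\Phi[y+kqx]=0$, so $y+kqx=\gamma(t)U$ for some function $\gamma$. By \eqref{jacobi}, $\gamma'=-1/b$, where $b=(1-\alpha+2\alpha k)^{-1}$. Taking $q=0$ in \eqref{bounds} gives $\gamma\approx|t|$, so $\gamma=|t|/b$. With $a=kb$ this reads
\[
tG_t=bG+(a-b)qG_q,
\]
which integrates to \eqref{ss}. The function $g=G(\cdot,-1)$ satisfies
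\[
g''=\big(bg+(a-b)qg'\big)^{-\sigma-1},\qquad g'(0)=0,
\]
so it is determined by $a$, $b$ and $g(0)$. The admissible rescalings with $T=1$ preserve \eqref{ss} and change $g(0)$ arbitrarily. This proves the last claim of the lemma.

Finally suppose $a=b$. Then $(xy)_q=g''(g-2qg')=(bg)^{-\sigma-1}(g-2qg')$. The product $xy$ vanishes at $q=0$ and as $q\to\infty$, and $qg^{-\sigma}\to0$ since $\sigma>1$. Integration by parts gives
\[
0=\int_0^\infty g^{-\sigma-1}(g-2qg')\,dq=\Big(1-\frac2\sigma\Big)\int_0^\infty g^{-\sigma}dq.
\]
This is impossible because $\sigma<2$. \qed

\section{Proof of the main theorem in the compact case}

We first give two criteria for a single crossing. The number of sign changes of $G-\bar G$ on $(0,\infty)$ is that of $h-\bar h$ on $(0,\frac\pi2)$. It does not change if the same positive diagonal matrix is applied to both bodies.

\begin{lemma}\label{cross}
Consider symmetric bodies whose functions $G$ are $C^1$ on $(0,\infty)$.
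\begin{enumerate}
\item If $\bar L/L+W/\bar W<1$, then $G-\bar G$ has at most one zero in $(0,\infty)$.
\item Let $K_i\to S$ and $\bar K_i\to\diag(d_1,d_2)S$, with $d_1,d_2\in(0,\infty)\setminus\{1\}$. Suppose $S$ is the square or a time slice of a model solution. Then $G_i-\bar G_i$ has at most one zero in $(0,\infty)$ for large $i$.
\end{enumerate}
\end{lemma}

\emph{Proof.} (1) At a zero we have $G=\bar G\ge\max(qL,\bar W)$. So
\[
q(G-\bar G)_q=G-y-q\bar x\ge G-W-q\bar L\ge G\,(1-W/\bar W-\bar L/L)>0.
\]

(2) Let $g$ be the function $G$ of $S$. The ratio $G_i/\bar G_i$ converges uniformly on $(0,\infty)$ to $g(q)/(d_2\,g(qd_1/d_2))$. This limit has end values $1/d_2\ne1$ and $1/d_1\ne1$. So the zeros of $G_i-\bar G_i$ stay in a compact subset of $(0,\infty)$, where by convexity the derivatives also converge uniformly. If $d_1=d_2$ there are no zeros. Otherwise, note that $qg'/g=qx/(qx+y)$ is strictly increasing for both kinds of $S$. So the logarithmic derivative of the limit ratio never vanishes, and for large $i$ the ratio $G_i/\bar G_i$ is strictly monotone on that compact set's convex hull. \qed

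\smallskip
\emph{Proof of Theorem \ref{main}(2).} By Lemmas \ref{exist} and \ref{sym}, it remains to show that any two ovals $K,\bar K$, placed as in Lemma \ref{sym}, satisfy $K=\bar K^\lambda$ for some $\lambda$. Put $D^\lambda=h-\bar h^\lambda$.

\smallskip
Step 1. \emph{For all $\lambda>0$ and $t<0$, $D^\lambda(\cdot,t)$ changes sign at most once on $(0,\frac\pi2)$.} By symmetry, $Z(D^\lambda)$ is four times this number of sign changes. In view of Lemma \ref{sturm}(1) and lower semicontinuity, it suffices to prove the claim for all but finitely many $\lambda$, along some sequence $t_i\to-\infty$.

\emph{The case $\alpha\ge\frac12$.} Choose $t_i$ so that $\bar L/L\to l$ and $\bar W/W\to\omega$ in $[0,\infty]$. By Lemma \ref{square},
\[
\bar L^\lambda/L\to d_1=\lambda^{-\alpha}l,\qquad\bar W^\lambda/W\to d_2=\lambda\omega,
\]
and both bodies converge to the square after their own normalizations. Apart from at most two values of $\lambda$, we have $d_1\ne1$ and $d_2\ne1$. If $d_1,d_2$ lie on the same side of $1$, one body contains the other for large $i$. If they lie on opposite sides and one of them is $0$ or $\infty$, Lemma \ref{cross}(1) applies, possibly with the bodies interchanged. Otherwise Lemma \ref{cross}(2) applies.

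\emph{The case $\frac13<\alpha<\frac12$.} By \eqref{bounds}, $\bar W^\lambda\approx\bar W$ and $\bar L^\lambda\approx\bar L$ for fixed $\lambda$ and large $|t|$. Suppose that $\bar W/W\to\infty$ along some sequence $t_i\to-\infty$. Then $\bar L/L\to0$ by \eqref{bounds}, and Lemma \ref{cross}(1) applies for every $\lambda$. The same holds, with the bodies interchanged, if $\bar W/W\to0$ along a sequence. So we may assume that $W\approx\bar W$ as $t\to-\infty$.

Let $\mathcal P$ be the set of pairs of model solutions that are limits of
\[
\big(\Delta_i^{-1}K(T_it),\ \Delta_i^{-1}\bar K(T_it)\big),\qquad T_i\to\infty,
\]
with admissible $(T_i,\Delta_i)$. It is nonempty by Lemma \ref{compact}, and the two members of any pair have $W\approx\bar W$ for all $t<0$. By a diagonal argument, a simultaneous blow-down limit of a pair in $\mathcal P$ is again in $\mathcal P$. Take such a limit once. By Lemma \ref{selfsim} we get a pair $(S,\bar S)\in\mathcal P$ of self-similar solutions. Since $W\approx\bar W$ for all $t$, their exponents $b$ agree, and hence so do their exponents $a$. Therefore $\bar S=\diag(r_1,r_2)S$ for some $r_1,r_2>0$.

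Along the sequence that defines this pair, $\Delta_i^{-1}K(-T_i)\to S(-1)$ and
\[
\Delta_i^{-1}\bar K^\lambda(-T_i)\to\lambda\bar S(-\lambda^{-1-\alpha})=\diag\big(r_1\lambda^{1-(1+\alpha)a},\ r_2\lambda^{1-(1+\alpha)b}\big)S(-1).
\]
Because $2\alpha a+(1-\alpha)b=1$ and $a\ne b$, neither $a$ nor $b$ equals $1/(1+\alpha)$. So Lemma \ref{cross}(2) applies for all but at most two values of $\lambda$. This completes Step 1.

\smallskip
Step 2. By Lemma \ref{thin}, we may fix $t$ so negative that $W(t)<R(t):=((1+\alpha)|t|)^{1/(1+\alpha)}$. The same lemma shows that $\bar W^\lambda(t)\to0$ as $\lambda\to0$. By (F1), $\bar W^\lambda(t)\to R(t)$ as $\lambda\to\infty$. So $D^\lambda(\frac\pi2,t)$ is positive for small $\lambda$ and negative for large $\lambda$. In particular the set
\[
J_t=\{\lambda>0:\ K(t)=\bar K^\lambda(t)\}
\]
is compact.

Suppose $J_t$ is empty. By Lemma \ref{sturm}(2) every $D^\lambda(\cdot,t)$ changes sign on $(0,\frac\pi2)$, and by Step 1 it does so exactly once. The patterns $(-,+)$ and $(+,-)$ then divide $(0,\infty)$ into two disjoint open sets. The first contains all small $\lambda$ and the second all large $\lambda$, which is impossible.

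Thus $J_t$ is nonempty and compact for all sufficiently negative $t$. By forward uniqueness, $J_t\subset J_{t'}$ for $t<t'$. So some $\lambda$ lies in every $J_t$, and $K=\bar K^\lambda$. \qed

\smallskip
\emph{Remark.} For $\frac13<\alpha\le1$ the oval is smooth and strictly convex, and for $\frac12<\alpha\le1$ it is, by uniqueness, the solution of \cite{B}. For $\alpha>1$ both $F_0$ and $F_1$ are comparable to $1$ on $[0,1]$. Since $L/W\to\infty$, \eqref{LW} forces $\delta=0$ for large $|t|$, and then $\int_0^\infty G_{qq}\,dq\le CW<L$. So the oval has two flat sides at all sufficiently early times, and for $\alpha>1$ the circle is the only compact ancient solution with $\kappa>0$ everywhere. Convexity cannot be dropped from Theorem \ref{main}, since for $\alpha=1$ there are compact embedded nonconvex ancient solutions \cite{Cha,ZOKA}.

\end{document}
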